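\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\numberwithin{equation}{section}

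\begin{document}

\title[Chaos of positive volume for a random potential]{Chaos of positive volume for natural Hamiltonian systems with a random potential, in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V^L$ be a Gaussian random potential on the $d$-dimensional torus, $d\geq2$, with correlation length $1/L$ and regularity exponent $s\in(2,\frac52)$, and let $H^L:=\frac12|p|^2+V^L(q)$. We prove that, with a probability tending to~1 as $L\to\infty$, a positive fraction of any given energy shell consists of trajectories whose $2d-2$ nontrivial Lyapunov exponents are all nonzero. This fraction tends to~1 at high energies. In particular, the metric entropy divided by~$L$ converges in probability to a positive constant, and no $C^1$ first integral is independent of the energy almost everywhere.
\end{abstract}

\maketitle

\section{Introduction}

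A particle moving in a typical potential is expected to be chaotic, in the sense that an initial condition picked at random has a definite chance of being exponentially unstable. Most of what has been proved about typical Hamiltonian systems is much weaker. Markus and Meyer~\cite{MM} showed that generic Hamiltonians are not integrable. For natural Hamiltonians
\[
H(q,p):=\tfrac12|p|^2+V(q)\,,
\]
where only the potential can be varied, Enciso, Peralta-Salas and Romaniega~\cite{EPR} proved that a random trigonometric polynomial of high degree gives rise to many horseshoes with high probability; see~\cite{EGP} for generic potentials on~$\TT^2$ at low energies. However, horseshoes have zero volume, so these results say nothing about a randomly chosen trajectory. The property that one would like to have is positive metric entropy, that is, positive Lyapunov exponents on a set of positive volume.

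This property is notoriously hard to verify, because the expansion accumulated along a trajectory can be undone later on. It holds for some special potentials in two dimensions~\cite{DL,Kn}. It can be created by carefully designed perturbations of area-preserving maps~\cite{BT} and of integrable Hamiltonians~\cite{BCI}, the latter perturbations depending on the momenta. Very recently, it has been established for the standard map with a large parameter~\cite{OAI,Sl}. One can also obtain positive exponents by adding a noise that is renewed at each time step~\cite{BXY,BXYa}. A random potential, in contrast, is sampled only once and defines a deterministic flow. Its trajectories are known to be diffusive on the finite time scales of the weak coupling limit~\cite{KP}, and the ergodic theory of the model was set up in~\cite{KS}. To our knowledge, positive metric entropy has not been established for any Gaussian ensemble of potentials.

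Our objective is to prove it in any dimension, and to show that at high energies nearly all trajectories are hyperbolic. The proof rests on two ideas. Firstly, if a trajectory passes only once through a thin tube, then one can resample the Hessian of the potential in the tube without changing the trajectory. This makes it very unlikely that the future cancels the expansion of the past, up to an error of order $\log(1/\rho)$, where $\rho$ is the width of the tube. Secondly, tubes of width $\exp(-T^\gamma)$, with $\gamma<1$, are available for trajectories of duration~$T$, whatever the dynamics looks like. Indeed, a close return requires the midpoint of the loop to have a fairly close return in half the time, and this can be iterated. The errors are therefore summable over dyadic time scales, and the Lyapunov exponents are determined, up to a small error, by a finite-time computation.

Let us describe the ensemble. Throughout the paper we fix
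\[
d\geq2\,,\qquad 2<s<\tfrac52\,,
\]
and an even function $m:\RR^d\to(0,\infty)$, continuous at almost every point, with
\begin{equation}\label{profile}
C^{-1}(1+|\xi|)^{-s-d/2}\leq m(\xi)\leq C(1+|\xi|)^{-s-d/2}\,.
\end{equation}
Let $a_n$, $n\in\ZZ^d$, be standard complex Gaussian variables, independent except for the relation $a_{-n}=\overline{a_n}$ (with $a_0$ standard real). On $\TT^d:=(\RR/2\pi\ZZ)^d$ we set
\[
V^L(q):=L^{-d/2}\sum_{n\in\ZZ^d}m(n/L)\,a_n\,e^{in\cdot q}\,,\qquad H^L(q,p):=\tfrac12|p|^2+V^L(q)\,.
\]
This covers the Mat\'ern fields with smoothness parameter~$s$. The ensemble of~\cite{EPR} essentially corresponds to the indicator function of a cube, and it satisfies~\eqref{profile} once an independent tail, of arbitrarily small amplitude, is added to it.

Almost surely $V^L\in C^{2,\alpha}$ for all $\alpha<s-2$, so the flow is of class $C^{1,\alpha}$ and Pesin theory applies. At almost every point, its Lyapunov exponents are $0,0,\pm\la_1,\dots,\pm\la_{d-1}$ with $\la_1\geq\cdots\geq\la_{d-1}\geq0$. The point is {\em hyperbolic}\/ if $\la_{d-1}>0$. For a nonempty bounded open interval~$I$, we denote the corresponding energy shell by $\Omega^L_I:=\{H^L\in I\}$.

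\begin{theorem}\label{T1}
For every such interval~$I$, the following statements hold.
\begin{enumerate}
\item There are constants $\bar\la_1\geq\cdots\geq\bar\la_{d-1}>0$ such that
\[
\frac1{L\vol\Omega_I^L}\int_{\Omega^L_I}\la_j\,dq\,dp\longrightarrow\bar\la_j
\]
in probability as $L\to\infty$.
\item There is $\nu>0$ such that, with a probability tending to~$1$ as $L\to\infty$, one has $\la_{d-1}\geq\nu L$ on a subset of $\Omega^L_I$ of volume at least $\nu\vol\Omega^L_I$.
\item Let $I=(E,2E)$ with $E$ large enough. With a probability tending to~$1$ as $L\to\infty$, one has $\la_{d-1}\geq L/E$ on all of $\Omega^L_I$ except for a subset of volume at most $E^{-1/20}\vol\Omega^L_I$.
\end{enumerate}
\end{theorem}

The factor~$L$ is the inverse of the time that it takes to cross a correlation length. The powers of~$E$ in~(iii) are not meant to be sharp. As a consequence of the theorem we obtain the following result, in which no nondegeneracy or involution of the first integrals is assumed:

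\begin{corollary}\label{cor}
The metric entropy of the flow on $\Omega_I^L$, with respect to the normalized volume and divided by~$L$, converges in probability to $\bar\la_1+\cdots+\bar\la_{d-1}>0$. Moreover, with a probability tending to~$1$, there is a subset of $\Omega_I^L$ of volume at least $\nu\vol\Omega^L_I$ on which $dF\wedge dH^L=0$ for every first integral $F$ of class~$C^1$.
\end{corollary}

The condition $s<\frac52$ is what makes the iteration on close returns converge. We do not prove the theorem for smoother potentials, and in particular not for the trigonometric polynomials of~\cite{EPR}. We make no claim of ergodicity either.

Several ingredients have precedents. Comparing finite-time exponents at times $T$ and $2T$ is standard for Schr\"odinger cocycles~\cite{GS}, and the use of noise to prevent cancellations is the mechanism of~\cite{BXY}. An induction on the time of close returns appears in the work of Kaloshin and Hunt on prevalent diffeomorphisms~\cite{KH}. The control of the linearized flow through the curvature is a form of Franks' lemma~\cite{Co,LRR}. Lemma~\ref{L.growth} adapts the spectral gap argument of Shubin, Vakilian and Wolff~\cite{SVW}, combined with a conditioning on partial flags in the spirit of~\cite{BDQ}.

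The paper is organized as follows. In Section~\ref{S.Rd} we rescale the potential and prove a resampling lemma. Section~\ref{S.linear} studies how the Hessian of the potential acts on the linearized flow. Close returns are estimated in Section~\ref{S.returns}, and the rate of convergence of the Lyapunov exponents is derived in Section~\ref{S.rate}. In Section~\ref{S.positive} we show that the exponents are positive for the limiting potential on~$\RR^d$. Finally, Theorem~\ref{T1} and Corollary~\ref{cor} are proved in Section~\ref{S.proof}.

\section{Random potentials on large tori and on $\RR^d$}\label{S.Rd}

For $1\leq L<\infty$, let $W^L(q):=V^L(q/L)$. This is a stationary field on the torus $\TT_L:=(\RR/2\pi L\ZZ)^d$. Let $W^\infty$ be the stationary Gaussian field on $\TT_\infty:=\RR^d$ with spectral density~$m^2$. We write $W$ for any of these fields, $\cH$ for its Cameron--Martin space and $B_r$ for the ball of radius~$r$ centered at the origin. We also set
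\[
D:=d-1\,,\qquad \kappa:=(s-2)/3\,.
\]

\begin{lemma}\label{L.basic}
The following statements hold, with constants independent of~$L$.
\begin{enumerate}
\item For $0<\alpha<s-2$, one has $\bP(\|W\|_{C^{2,\alpha}(B_3)}>u)\leq Ce^{-cu^2}$.
\item As $L\to\infty$, $W^L$ converges in law to $W^\infty$ in $C^2_{\rm loc}(\RR^d)$. The field $W^\infty$ is ergodic under translations.
\item The norm of $\cH$ is equivalent to that of $H^{s+d/2}(\TT_L)$.
\item For $0<\rho<1$, one can write $W=W_1+W_2$ with independent Gaussian fields such that the Cameron--Martin norm of $W_2$ is equivalent to $\|(\rho^{-2}-\Delta)^{s/2+d/4}\,\cdot\,\|_{L^2}$ and, with probability at least $1-C\rho^\kappa$,
\begin{equation}\label{small}
\|W_2\|_{C^1(B_2)}\leq\rho^{1+\kappa}\,,\qquad \|W_2\|_{C^2(B_2)}\leq1\,.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the part of $W$ with frequencies of size~$2^k$. Its derivatives of order~$j$ have standard deviation $O(2^{k(j-s)})$, so the expectation of their supremum over $B_3$ is $O(\sqrt{k+1}\,2^{k(j-s)})$. Summing over~$k$ and using Gaussian concentration gives~(i). Thus the laws are tight in $C^2_{\rm loc}$. The covariances converge because they are Riemann sums, and $W^\infty$ is ergodic because its spectral measure has no atoms~\cite{NS}. This is~(ii). Item~(iii) follows from~\eqref{profile}.

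For~(iv), replace $m$ by $m_2:=c(\rho^{-1}+|\xi|)^{-s-d/2}\leq m/2$ to define $W_2$, and by $(m^2-m_2^2)^{1/2}$ to define~$W_1$. The same dyadic estimate gives $\bE\|W_2\|_{C^j(B_2)}\leq C\rho^{2+2\kappa-j}$ for $j=1,2$, and we conclude with Markov's inequality.
\end{proof}

It is convenient to consider the slightly more general Hamiltonian
\[
H:=\tfrac12|p|^2+U(q)\,,\qquad U:=\ep W+U_0\,,
\]
where $0<\ep\leq1$. The term $U_0$ is zero except in the proof of Theorem~\ref{T.pos}. There $L=\infty$, and $U_0$ is a uniformly distributed translate, independent of~$W$, of a smooth periodic function with $|\nabla U_0|+|\nabla^2U_0|\leq1$. Our constants may depend on $d,s,m,I$ and on a lower bound for~$U_0$, but not on $L$, $\ep$ or the period of~$U_0$.

The flow is almost surely complete, since $\nabla U$ grows at most linearly. We denote by $z(t)=(q(t),p(t))$ the trajectory with initial condition $(0,p)$. On the space of pairs $(U,p)$ we consider the finite measure
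\[
d\mu:=1_{\{H(0,p)\in I\}}\,d\bP(U)\,dp\,.
\]
By Liouville's theorem and the stationarity of~$U$, this measure is invariant under the flow $(U,p)\mapsto(U(\cdot+q(t)),p(t))$; see~\cite{KS}. When $L<\infty$, integrating with respect to~$\mu$ amounts to taking the expectation of $(2\pi L)^{-d}\int_{\{H\in I\}}\cdot\;dq\,dp$.

Let $X$ be the Hamiltonian vector field. Away from equilibria, $\ker dH/\RR X$ is a symplectic space of dimension~$2D$. We identify it with the orthogonal complement of $X$ and $\nabla H$, so that its Euclidean and symplectic structures are compatible. The linearized flow induces symplectic maps $A(t,t')$ from this space at $z(t)$ to this space at~$z(t')$. For $0\leq j\leq D$ we put
\[
g_j(t,t'):=\log\|{\wedge^j}A(t,t')\|\,,\qquad g_j(T):=g_j(0,T)\,.
\]
The function $g_j(t,t')$ is nonnegative and symmetric, and it satisfies the triangle inequality. By Gronwall's inequality,
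\begin{equation}\label{L2}
g_j(T)\leq j\int_0^T\big(1+|\nabla^2U(q(t))|\big)\,dt\,,\qquad\|g_j(T)\|_{L^2(\mu)}\leq CT\,.
\end{equation}
Let $\cI$ be the $\si$-algebra of invariant sets. Kingman's theorem gives, for every $T_0>0$,
\begin{equation}\label{kingman}
\La_j:=\la_1+\cdots+\la_j=\lim_{T\to\infty}\frac{g_j(T)}T\leq\bE_\mu\Big[\frac{g_j(T_0)}{T_0}\,\Big|\,\cI\Big]\,.
\end{equation}

The next lemma says that, given a piece of trajectory, the perturbations that do not affect it are still Gaussian. This requires a proof because the trajectory depends on the potential.

\begin{lemma}\label{L.resample}
Fix $p$, $U_0$ and $T>0$, and let $\Gamma:=q|_{[0,T]}$. Let $\Psi$ be a continuous map from $C^2([0,T],\RR^d)$ to the linear operators $\RR^N\to\cH$ of norm at most~$1$. Suppose that, for every curve, the functions in the range of the corresponding operator have zero gradient along that curve. Then, after enlarging the probability space,
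\[
W=W'+\Psi(\Gamma)\xi\,,
\]
where $\xi$ is a standard Gaussian vector independent of $(W',\Gamma)$.
\end{lemma}

\begin{proof}
For $h>0$, let $\Gamma_h$ solve the delayed equation $\ddot\Gamma_h(t)=-\nabla U(\Gamma_h((t-h)_+))$ with the same initial data. Recall that, conditionally on the values of $\nabla W$ on a fixed compact set, $W$ is Gaussian, and its Cameron--Martin space consists of the functions in $\cH$ whose gradient vanishes on that set~\cite{Bo}. The restriction of $\Gamma_h$ to $[kh,(k+1)h]$ is determined by the values of $\nabla W$ on $\Gamma_h([0,kh])$, so we can apply this fact successively to the conditional laws. We find that, given $\Gamma_h$ and $\nabla W\circ\Gamma_h$, the field $W$ is Gaussian with Cameron--Martin space $\{\psi\in\cH:\nabla\psi\circ\Gamma_h=0\}$.

Since $\Psi(\Gamma_h)$ is a contraction into this space, the conditional covariance dominates that of $\Psi(\Gamma_h)\xi$. Hence we can write $W=W_h'+\Psi(\Gamma_h)\xi_h$, with $\xi_h$ standard and independent of $(W'_h,\Gamma_h)$.

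The pairs $(W,\xi_h)$ are tight, so they converge in law to some $(W,\xi)$ along a sequence $h\to0$. Also, $\Gamma_h\to\Gamma$ in $C^2$ whenever $h\to0$ and the potentials converge in $C^2_{\rm loc}$. Therefore $(W_h',\Gamma_h,\xi_h)$ converges in law to $(W-\Psi(\Gamma)\xi,\Gamma,\xi)$, and independence passes to the limit.
\end{proof}

\section{The linearized flow along a piece of trajectory}\label{S.linear}

Take coordinates $q=(x,y)\in\RR\times\RR^D$ with the $x$-axis pointing along $p(0)$, and write $p=(v,P)$ and $v_0:=|p(0)|$. As long as $v>0$, a trajectory of energy~$h$ is a graph $y=f(x)$, and it solves the Hamiltonian system
\begin{equation}\label{graph}
\frac{dy}{dx}=\frac Pv\,,\qquad\frac{dP}{dx}=-\frac{\pd_yU}v\,,\qquad v=\big(2h-2U-|P|^2\big)^{1/2}\,.
\end{equation}
The linearization of~\eqref{graph} represents the cocycle~$A$. On an interval $x_0\leq x\leq x_0+b$, we write it in the variables
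\begin{equation}\label{rescale}
t:=(x-x_0)/b\,,\qquad \zeta=(\zeta_1,\zeta_2):=(\delta y,\,b\,\delta P/v_0)\,.
\end{equation}
Let us add to $U$ a function that vanishes on the graph together with its gradient, and whose Hessian in~$y$ along the graph is $(v_0/b)^2S(t)$. The trajectory does not change, and the linearized system becomes
\begin{equation}\label{control}
\dot\zeta=(\zeta_2,0)+\mathcal E(t)\zeta-w(t)\,\big(0,S(t)\zeta_1\big)\,,\qquad0\leq t\leq1\,,
\end{equation}
with $w:=v_0/v$ and with a Hamiltonian matrix $\mathcal E$ that does not depend on~$S$. We say that such a system is {\em $\delta$-free}\/ if $|\mathcal E|+|w-1|\leq\delta$, and we denote its time-one map by $G(S)\in\Sp(2D)$. By differentiating~\eqref{graph}, one sees that the system is $\delta$-free provided that, along the piece of trajectory,
\begin{equation}\label{freecond}
\frac{|p-p(0)|}{v_0}+\frac{b\,|\nabla U|}{v_0^2}+\frac{b^2|\nabla^2U|}{v_0^2}\leq c\delta\,.
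\end{equation}

We fix a nonnegative function $\phi\in C_c^\infty((0,1))$ that is not identically zero. The symmetric $D\times D$ matrices are denoted by $\mathrm{Sym}$.

\begin{lemma}\label{L.control}
There are $\delta>0$ and a finite-dimensional Euclidean space $\cS\subset C^\infty_c((0,1),\mathrm{Sym})$, containing $t^k\phi(t)\,\mathrm{Sym}$ for $k=0,1,2$, with the following property. For any $\delta$-free system, any $A,B\in\Sp(2D)$, $j\leq D$ and $u>0$,
\[
\big|\{S\in\cS:|S|\leq1\,,\;\|{\wedge^j}(BG(S)A)\|\leq u\,\|{\wedge^j}B\|\,\|{\wedge^j}A\|\}\big|\leq Cu^c\,.
\]
\end{lemma}

\begin{proof}
Let $G_0(S)$ be the time-one map of the $0$-free system. Let $\mathcal U_t$ be the group of time-one maps of the quadratic Hamiltonians $\langle S(\zeta_1+t\zeta_2),\zeta_1+t\zeta_2\rangle$, $S\in\mathrm{Sym}$. Approximating sums of Dirac masses, we see that the closure of the range of $G_0$ contains $G_0(0)\,\mathcal U_{t_k}\cdots\mathcal U_{t_1}$ whenever $0<t_1<\cdots<t_k<1$.

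These products are polynomial in the~$t_i$. Hence a linear functional that vanishes on all the matrices $\wedge^jG_0(S)$ also vanishes on the exterior powers of the products with arbitrary real~$t_i$. The groups $\mathcal U_0$ and $\mathcal U_1$ are opposite unipotent subgroups, so they generate $\Sp(2D)$. Thus the matrices $\wedge^jG_0(S)$ span the same linear space as $\wedge^j\Sp(2D)$. We choose finitely many controls $S_i$ that suffice for every~$j$, and we take for $\cS$ a space that contains them in its unit ball.

By the symplectic singular value decomposition, there is an orthogonal symplectic matrix $O$ with $\|{\wedge^j}(BOA)\|=\|{\wedge^j}B\|\|{\wedge^j}A\|$. Since $\wedge^jO$ is a combination of the $\wedge^jG_0(S_i)$ with bounded coefficients,
\[
\max_i\|{\wedge^j}(BG_0(S_i)A)\|\geq2c\,\|{\wedge^j}B\|\,\|{\wedge^j}A\|\,.
\]
For small $\delta$, the same bound holds for $G$ with $c$ in place of~$2c$. Therefore some entry of $\wedge^j(BG(S)A)/(\|{\wedge^j}B\|\|{\wedge^j}A\|)$ is bounded below at a point of the real unit ball. This entry is an entire function of~$S$, uniformly bounded on the complex ball of radius~2. The claim now follows from the Remez-type inequality for analytic functions~\cite{Br}, which bounds the measure of the set where such a function is at most~$u$ by $Cu^c$.
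\end{proof}

The second lemma shows that small random controls make all the $D$ largest singular values $s_1\geq\cdots\geq s_D$ grow, regardless of the background.

\begin{lemma}\label{L.growth}
Let $\delta$ and $\si$ be small enough, and let $G_1,\dots,G_n$ be the time-one maps of $n$ given $\delta$-free systems. Let $\xi_1,\dots,\xi_n$ be independent standard Gaussian vectors in~$\cS$, and let $A,B\in\Sp(2D)$. Then $\Pi:=B\,G_n(\si\xi_n)\cdots G_1(\si\xi_1)\,A$ satisfies
\[
\bP\big(\log s_D(\Pi)\leq c\si^2n\big)\leq Ce^{-c\si^2n}\,.
\]
\end{lemma}

\begin{proof}
Let $F$ be an isotropic subspace of dimension $D-1$, and let $F^\omega$ be its symplectic orthogonal. A symplectic matrix $G$ induces an area-preserving map $G_F$ from the plane $F^\omega/F$ to the plane $(GF)^\omega/GF$. After choosing oriented orthonormal frames, we regard $G_F$ as an element of $\SL(2,\RR)$.

We first show that $S\mapsto(G(S)F,G(S)_F)$ is a submersion at $S=0$, uniformly in~$F$ and in the system. The target is the homogeneous space of isotropic subspaces equipped with a symplectic frame of the quotient. By compactness, it is enough to treat the $0$-free system. If we identify the symplectic Lie algebra with the quadratic forms, the stabilizer consists of the forms that vanish on~$F^\omega$. The image of the differential of~$G_0$ contains all the forms
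\[
\langle S_0\zeta_1,\zeta_1\rangle+2\langle S_1\zeta_1,\zeta_2\rangle+\langle S_2\zeta_2,\zeta_2\rangle\,,\qquad S_i\in\mathrm{Sym}\,,
\]
and we must check that their restrictions give every quadratic form on~$F^\omega$. Otherwise they would all annihilate a nonzero symmetric tensor with range in~$F^\omega$. Such a tensor is of the form $\left(\begin{smallmatrix}0&Z\\-Z&0\end{smallmatrix}\right)$ with $Z$ antisymmetric. Its range is $\operatorname{ran}Z\times\operatorname{ran}Z$, a symplectic subspace of dimension at least~4. This is impossible, because the symplectic form has rank~2 on~$F^\omega$.

Hence, for every~$F$, the law of $(G_i(\si\xi_i)F,G_i(\si\xi_i)_F)$ dominates a fixed multiple of the uniform law on a product of two balls of radius comparable to~$\si$. Let $\mathcal B$ be the ball of radius $c\si$ around the identity of $\SL(2,\RR)$. We can then realize step~$i$ with the help of an independent coin, which succeeds with a fixed positive probability, in such a way that the following holds. Given a success and given the new subspace, the $\SL(2,\RR)$ factor is Haar distributed on a left translate of~$\mathcal B$. Conditionally on all the coins and on the whole sequence of subspaces, the $n$ factors are independent.

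Let $\pi$ be the unitary representation of $\SL(2,\RR)$ on $L^2(\RR^2)$. It has no almost invariant vectors, since there is no invariant probability on the projective line. Thus any unit vector $\varphi$ is moved a distance at least~$c$ by some element of a fixed compact set. This element is a product of $C/\si$ elements of the ball $\mathcal B'$ of radius $c\si/3$, so some $g\in\mathcal B'$ satisfies $\|\pi(g)\varphi-\varphi\|\geq c\si$. Let $h,h'$ be independent and Haar distributed on a left translate of~$\mathcal B$. Comparing $\pi(h')\varphi$ with both $\pi(h)\varphi$ and $\pi(hg)\varphi$, we get
\[
1-\|\bE\pi(h)\varphi\|^2=\tfrac12\bE\|\pi(h)\varphi-\pi(h')\varphi\|^2\geq c\si^2\,.
\]
So each success contributes a factor $1-c\si^2$ to the norm of the conditional expectation of $\pi(\Pi_F)$, and therefore $\|\bE\pi(\Pi_F)\|\leq e^{-c\si^2n}$. If $\varphi$ is the normalized indicator function of the unit disk, then $\langle\pi(h)\varphi,\varphi\rangle\geq\|h\|^{-1}$. It follows that
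\begin{equation}\label{fiber}
\bE\|\Pi_F\|^{-1}\leq e^{-c\si^2n}\qquad\text{for every }F\,.
\end{equation}

To conclude, identify $F$ with a unit $(D-1)$-vector. Let $F_*$ be an isotropic subspace on which $\wedge^{D-1}\Pi$ attains its norm. Then
\[
\|\Pi_F\|\leq\frac{\|{\wedge^D}\Pi\|}{|(\wedge^{D-1}\Pi)F|}\leq\frac{s_D(\Pi)}{|\langle F,F_*\rangle|}\,.
\]
Choose $F$ uniformly at random, independently of~$\Pi$. The law of $|\langle F,F_*\rangle|$ does not depend on~$F_*$, and by analyticity it gives mass at most $Cu^c$ to $[0,u]$. Together with~\eqref{fiber} and Markov's inequality, this proves the lemma.
\end{proof}

We now realize the controls by functions in~$\cH$. When $L<\infty$, we will only need functions supported in~$B_2$.

\begin{lemma}\label{L.tube}
Let $0<\rho\leq\min\{1,b\}$, and let $f\in C^2([0,(n+2)b],\RR^D)$ satisfy $|f'|\leq1$ and $|f''|\leq1/(10\rho)$. For each $S=(S_1,\dots,S_n)\in\cS^n$ there is a function $\psi_{f,S}\in\cH$, linear in~$S$ and continuous in~$f$, with the following properties.
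\begin{enumerate}
\item It is supported in $\{b<x<(n+1)b\,,\ |y-f(x)|\leq2\rho\}$.
\item It vanishes on the graph of~$f$ together with its gradient. On the part of the graph with $ib\leq x\leq(i+1)b$, one has $\pd_y^2\psi_{f,S}=S_i(x/b-i)$.
\item $\|\psi_{f,S}\|_\cH\leq Cb^{1/2}\rho^{3/2-s}|S|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_k$ be the mollification of $f$, with an even kernel, at scale $\rho_k:=2^{-k}\rho$. Let $\chi$ be a cutoff supported in the unit ball of $\RR^D$ and equal to~1 on the ball of radius~$\frac12$. We set $S(x):=\sum_iS_i(x/b-i)$ and
\[
Q_k:=\tfrac12\langle S(x)(y-f_k),y-f_k\rangle\,,\qquad\chi_k:=\chi\big((y-f_k)/\rho_k\big)\,,
\]
\[
\psi_{f,S}:=\chi_0Q_0+\sum_{k\geq1}\chi_k\,(Q_k-Q_{k-1})\,.
\]
One has $|f_k-f|\leq2^{-k}\rho_k/10$, and the derivatives of order~$j$ of $f_k-f_{k-1}$ are $O(2^{-k}\rho_k^{1-j})$. Hence, on the $i$-th block, the derivatives of order~$j$ of the $k$-th term are $O(|S_i|2^{-k}\rho_k^{2-j})$, and its support has volume $O(b\rho_k^{D})$. Interpolating between Sobolev norms of integer order, we find that the $H^{s+d/2}$ norm of this term is at most
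\[
Cb^{1/2}\rho^{3/2-s}\,2^{-k(5/2-s)}|S|\,.
\]
The series thus converges in $\cH$ and in~$C^2$, uniformly in~$f$. Near the graph, the $k$-th partial sum equals~$Q_k$, which gives~(ii).
\end{proof}

When we combine this with Lemma~\ref{L.resample}, the curves of interest will satisfy the hypotheses on~$f$ with room to spare. We then tacitly multiply $\psi_{f,S}$ by a continuous function of the curve that equals~1 on those curves and vanishes where the hypotheses fail.

\section{Close returns}\label{S.returns}

In this section we bound from below the distance between any two points of a long trajectory. A trajectory and its time reversal see the same potential, so we measure distances by
\[
\dist(z,z'):=\min\{|z-z'|,|z-\bar z'|\}\,,\qquad\text{where }\overline{(q,p)}:=(q,-p)\,.
\]
We fix constants $K$ and $\beta$, and define $\gamma$, as follows:
\[
s-\tfrac12<K<\beta<2\,,\qquad\gamma:=\frac{\log K}{\log\beta}<1\,.
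\]
Let $T\geq1$ and $M\geq M_0(T/\ep)^4$, where $M_0$ is a large constant, and put
\[
\ell_0:=M^{-2}\,,\qquad\ell:=M^{-6}\,,\qquad\tau_0:=(10\log M)^{-1}\,.
\]
The symbol $o(1)$ refers to the limit $M\to\infty$.

\begin{definition}
The trajectory is {\em tame}\/ on an interval~$J$ if, for all $t\in J$, one has $M^{-1}\leq|p(t)|\leq\log M$, and $|\nabla U|+|\nabla^2U|\leq\log M$ on the ball of radius~2 centered at~$q(t)$. An interval $[t_*,t_*+\ell]\subset J$ is {\em $\rho$-isolated}\/ in~$J$ if $|q(t)-q(t')|\geq10\rho$ for all $t\in[t_*,t_*+\ell]$ and all $t'\in J$ with $|t-t'|\geq\ell$.
\end{definition}

\begin{lemma}\label{L.tame}
Outside a set of $\mu$-measure $M^{-1/2}$, the trajectory is tame on $[-T,T]$. In that case, $\dist(z(t),z(t'))\geq M^{-4}$ for all $t,t'\in[-T,T]$ with $\ell_0\leq|t-t'|\leq\tau_0$.
\end{lemma}

\begin{proof}
Consider the conditions $2/M\leq|p|\leq\frac12\log M$ and $|\nabla U|+|\nabla^2U|\leq\log M$ on~$B_3$. They fail on a set of measure at most $CM^{-2}$, and they imply tameness for $|t|\leq(M\log M)^{-1}$. The first assertion follows from the invariance of~$\mu$ and a union bound.

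Near a tame trajectory, $X$ has Lipschitz constant at most $\log M$. Over a time~$\tau_0$, the vector $X(z(t))$ therefore changes by less than half of its length, so $|z(t)-z(t')|\geq\ell_0/(2M)$. Next, let $t_0$ be the midpoint of $t$ and~$t'$. The curves $z(t_0+r)$ and $\overline{z(t_0-r)}$ are trajectories whose initial distance is $2|p(t_0)|\geq2/M$. Gronwall's inequality gives $|z(t)-\overline{z(t')}|\geq1/M$.
\end{proof}

Separation in phase space implies separation in configuration space along a short subinterval, even if the trajectory crosses itself many times:

\begin{lemma}\label{L.isolated}
Let the trajectory be tame on $J\subset[-T,T]$, and let $J_0\subset J$ have length~$\ell_0$. Let $\theta\leq M^{-4}$, and suppose that $\dist(z(t),z(t'))\geq\theta$ whenever $t\in J_0$, $t'\in J$ and $|t-t'|\geq\ell_0$. Then $J_0$ contains an interval $[t_*,t_*+\ell]$ with $t_*\in\ell\ZZ$ that is $\rho$-isolated in~$J$, where $\rho:=\theta M^{-7}$.
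\end{lemma}

\begin{proof}
Over a time $O(\ell_0)$, the relative change of the velocity is $o(1)$. Hence $|q(t)-q(t')|\geq\ell/(2M)\geq10\rho$ if $\ell\leq|t-t'|\leq\ell_0$.

Cover $J$ by at most $M^3$ intervals $J'$ of length~$\ell_0$. Suppose that $|q(t)-q(t')|<10\rho$ for some $t\in J_0$ and $t'\in J'$ with $|t-t'|\geq\ell_0$. Choose the sign so that $\pm p(t)\cdot p(t')\geq0$, and let $u:=p(t)\mp p(t')$. Then $|u|\geq\theta/2$. By conservation of energy,
\[
u\cdot\big(p(t)\pm p(t')\big)=|p(t)|^2-|p(t')|^2=O(\rho\log M)\,.
\]
So the two speeds are nearly equal, and $u$ is nearly orthogonal to the bisector of $p(t)$ and $\pm p(t')$. Thus $u$ makes an angle of at least $\pi/5$ with the line $\RR p(t')$.

The difference $e(r):=q(t+r)-q(t'\pm r)$ satisfies $|\ddot e|\leq|e|\log M$, so $e(r)=ru+o(1)|ru|+O(\rho)$ for $|r|\leq\ell_0$. The chords of the trajectory near time~$t'$ are nearly parallel to~$p(t')$. Consequently, the distance from $q(t+r)$ to $q(J')$ is at least $c|r|\theta-C\rho$, which exceeds $10\rho$ unless $|r|\leq CM^{-7}$. Each $J'$ therefore spoils at most three of the candidate intervals. As there are at least $M^4-2$ candidates, one of them is isolated.
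\end{proof}

The next lemma shows that a loop that contains an isolated interval is unlikely to close up accurately.

\begin{lemma}\label{L.return}
There is a constant $C_0\geq4$ with the following property. Let $\theta\leq M^{-C_0}$ and $\rho:=\theta M^{-7}$. Consider the event that there is an interval $J=[t_-,t_+]\subset[-2T,2T]$ on which the trajectory is tame, in which $[0,\ell]$ is $\rho$-isolated, and for which $\dist(z(t_-),z(t_+))\leq\theta^K$. This event has $\mu$-measure at most~$M^{-9}$.
\end{lemma}

\begin{proof}
Fix $U_0$ and $p$ with $M^{-1}\leq|p|\leq\log M$. Write $W=W_1+W_2$ as in Lemma~\ref{L.basic}, and condition on~$W_1$. At the cost of a probability $C\rho^\kappa$, we can assume~\eqref{small}. Let $b:=v_0\ell/4$.

Consider the trajectory of $U_0+\ep W_1$ with the same initial data. On our event, it is a graph $y=f(x)$ over $[0,3b]$ with $|f'|\leq1$ and $|f''|\leq M^3$. Let $\tilde f$ be the mollification of $f$ at scale~$\rho$. With $\chi$ as in the proof of Lemma~\ref{L.tube} and $\phi_k(t):=t^k\phi(t)$, we define $2D$ functions
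\[
\psi_{k,i}:=\phi_k(x/b-1)\,\chi\big((y-\tilde f)/\rho\big)\,(y-\tilde f)_i\,,\qquad k=0,1\,,\quad1\leq i\leq D\,.
\]
They do not depend on~$W_2$. Their derivatives of order~$j$ are $O(\rho^{1-j})$ and their supports have volume $O(\rho^D)$, so their norms in the Cameron--Martin space of $W_2$ are $O(\rho^{1/2-s})$. Hence we can write $W_2=W_3+\sum\xi_{k,i}\psi_{k,i}$, where $\xi$ is independent of $W_3$ and has a density bounded by $C\rho^{2D(1/2-s)}$. We condition on~$W_3$ too. Let $\Xi_0$ be the set of $\xi$ for which~\eqref{small} holds, which is convex. Let $\Xi\subset\Xi_0$ be the set where our event occurs, and assume that it contains some point~$\xi^0$. The energy of the trajectory does not depend on~$\xi$.

For $\xi\in\Xi_0$, let $\mathcal T(\xi)$ be the value of $(y,P)$ when the trajectory first reaches $x=2b$. By~\eqref{small}, the trajectory stays within $C\rho^{1+\kappa}$ of the graph of~$f$, and therefore in the region where $\chi=1$. There $\pd_y\psi_{k,i}=\phi_ke_i$ and $\psi_{k,i}=O(\rho)$. Also,~\eqref{freecond} holds with $\delta=o(1)$. Differentiating~\eqref{graph} with respect to~$\xi$, we obtain, in the variables~\eqref{rescale},
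\[
\frac{\pd\mathcal T}{\pd\xi_{k,i}}=-\frac{\ep b^2}{v_0^2}\bigg[\bigg(\int_0^1(1-t)\phi_k\,dt\;e_i\,,\ \int_0^1\phi_k\,dt\;e_i\bigg)+o(1)\bigg]\,.
\]
The leading matrix is constant, and it is invertible because $\int\phi\int t^2\phi>(\int t\phi)^2$. Since $\Xi_0$ is convex, $\mathcal T$ is injective, and its Jacobian is at least~$M^{-C}$.

It remains to bound the measure of $\mathcal T(\Xi)$. Let $\xi\in\Xi$. During~$J$, the trajectory meets the supports of the $\psi_{k,i}$ only in its first passage from $x=b$ to $x=2b$. Before and after this passage, it is thus also a trajectory of the reference potential corresponding to~$\xi^0$. In particular, all the points $z(t_-)$ that arise lie on a single backward trajectory of the reference potential. Let $\Sigma$ be the part of it that they span, prolonged by a time~$\ell$ at both ends, together with its time reversal. Along $\Sigma$ the tameness bounds hold up to a factor of~2.

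Let $\mathcal N$ be the $3\theta^K$-neighborhood of $\Sigma$ in the energy level. Its Liouville measure is at most $M^C\theta^{2DK}$. The reference trajectory issuing from any point of $\mathcal T(\Xi)$ spends a time at least~$\ell$ in $\mathcal N$ during $[-1,2T+1]$. Now thicken $\mathcal T(\Xi)$ by flowing for a time $\ell/10$. By the invariance of the Liouville measure, the resulting set has measure at most $C(T/\ell)M^C\theta^{2DK}$. Hence $|\mathcal T(\Xi)|\leq M^C\theta^{2DK}$.

Putting these estimates together and integrating over~$p$, we find that the event has measure at most
\[
M^C\big(\theta^\kappa+\theta^{2D(K+1/2-s)}\big)\,.
\]
Since $K>s-\frac12$, this is at most $M^{-9}$ if $C_0$ is large enough.
\end{proof}

We can now prove the main result of this section. For $\tau_0\leq T_*\leq T$, let $\cG$ be the event that the trajectory is tame on $[-T,T]$ and that $\dist(z(t),z(t'))\geq M^{-4}$ for all $t,t'\in[-T,T]$ with $\ell_0\leq|t-t'|\leq T_*$.

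\begin{proposition}\label{P.returns}
There is a number $\theta\leq M^{-C_0}$ with
\[
\log(1/\theta)\leq C\,(T/T_*)^\gamma\log M
\]
such that, on $\cG$ and outside a set of $\mu$-measure $M^{-1}$, one has $\dist(z(t),z(t'))\geq\theta$ for all $t,t'\in[-T,T]$ with $|t-t'|\geq\ell_0$.
\end{proposition}

\begin{proof}
Let $T_k:=\beta^kT_*$ and $\theta_k:=M^{-C_0K^k}$, and let $k_1\leq C\log M$ be the first index with $T_{k_1}\geq2T$. We discard the events of Lemma~\ref{L.return} with $\theta=\theta_k$, $k<k_1$, shifted to all the times $t_*\in\ell\ZZ\cap[-T,T]$. Their total measure is at most~$M^{-1}$.

We claim that the distance is at least $\theta_k$ whenever $\ell_0\leq|t-t'|\leq T_k$. For $k=0$ this follows from the definition of~$\cG$. Assume it for some $k<k_1$, and let $J=[t_-,t_+]\subset[-T,T]$ have length between $T_k$ and~$T_{k+1}$. Let $J_0$ be the interval of length $\ell_0$ centered at the midpoint of~$J$. Since $\beta<2$, every time in $J$ is within $T_k$ of every time in~$J_0$. By Lemma~\ref{L.isolated}, $J_0$ contains an interval that is $\theta_kM^{-7}$-isolated in~$J$. As we have discarded the corresponding event, $\dist(z(t_-),z(t_+))>\theta_k^K=\theta_{k+1}$. This proves the claim. Finally, take $\theta:=\theta_{k_1}$, and note that $K^{k_1}=\beta^{\gamma k_1}\leq C(T/T_*)^\gamma$.
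\end{proof}

\section{Convergence of the Lyapunov exponents}\label{S.rate}

We keep the notation of the previous section. Our first goal is to show that $g_j$ is nearly additive at isolated intervals.

\begin{lemma}\label{L.additive}
There is a constant $C_1$ with the following property. Fix $\rho\leq M^{-20}$, $j\leq D$ and an interval $J=[t_-,t_+]\supset[0,\ell]$. Consider the event that the trajectory is tame on~$J$, that $[0,\ell]$ is $\rho$-isolated in~$J$, and that
\[
g_j(t_-,t_+)\leq g_j(t_-,0)+g_j(0,t_+)-C_1\log(1/\rho)\,.
\]
This event has $\mu$-measure at most $M^{-9}$.
\end{lemma}

\begin{proof}
Fix $U_0$ and $p$, and let $b:=v_0\ell/4$. On our event, $\Gamma:=q|_{[0,\ell]}$ is a graph $y=f(x)$ over $[0,3b]$. We apply Lemma~\ref{L.resample} with $\Psi(\Gamma)\xi:=c\rho^{s-3/2}\psi_{f,\xi}$, $\xi\in\cS$, which has norm at most~1 by Lemma~\ref{L.tube} with $n=1$. Condition on $(W',\Gamma)$, and suppose that the event occurs for some value~$\xi^0$.

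Since $[0,\ell]$ is isolated, the trajectory meets the support of the perturbation only once during~$J$. Hence the trajectory is the same on $J$ for every~$\xi$. In the variables~\eqref{rescale} on $[b,2b]$, we have
\[
A(t_-,t_+)=B\,G\big(\si(\xi-\xi^0)\big)\,A\,,\qquad\si:=c\ep\rho^{s-3/2}(b/v_0)^2\geq\rho^2\,.
\]
Here $G$ is the time-one map of a $\delta$-free system, by~\eqref{freecond}, and $A,B$ are scalar multiples of symplectic matrices that do not depend on~$\xi$.

Suppose that the event also occurs for~$\xi$. Then tameness gives $\si|\xi-\xi^0|\leq C\ell^2\log M\leq1$. It also shows that $\log\|{\wedge^j}A\|$ and $\log\|{\wedge^j}B\|$ differ from $g_j(t_-,0)$ and $g_j(0,t_+)$ by $O(\log M)$. Thus $\si(\xi-\xi^0)$ belongs to the set of Lemma~\ref{L.control} with $u=M^C\rho^{C_1}$. The density of $\si\xi$ is at most $\rho^{-2\dim\cS}$, so the conditional probability of the event is at most $\rho$ if $C_1$ is large enough. Integrating over $|p|\leq\log M$ completes the proof.
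\end{proof}

\begin{theorem}\label{T.rate}
For all $j\leq D$, $T\geq1$, $M\geq M_0(T/\ep)^4$ and $\tau_0\leq T_*\leq T$,
\begin{equation}\label{doubling}
\int\Big(\frac{g_j(T)}T-\frac{g_j(2T)}{2T}\Big)d\mu\leq C\,T^{\gamma-1}T_*^{-\gamma}\log M+C\big(\mu(\cG^c)+M^{-1}\big)^{1/2}\,.
\end{equation}
In particular, uniformly in $1\leq L\leq\infty$,
\begin{equation}\label{rate}
0\leq\int\Big(\frac{g_j(T)}T-\La_j\Big)d\mu\leq C\,T^{\gamma-1}\log^2(2T/\ep)\,.
\end{equation}
\end{theorem}

\begin{proof}
By the invariance of~$\mu$, the left-hand side of~\eqref{doubling} equals $(2T)^{-1}\int\Delta\,d\mu$, where
\[
\Delta:=g_j(-T,0)+g_j(0,T)-g_j(-T,T)\geq0\,.
\]
Let $\theta$ be given by Proposition~\ref{P.returns}, and let $\rho:=\theta M^{-7}$; we can assume that $C_0\geq13$. On~$\cG$ and outside a set of measure~$M^{-1}$, Lemma~\ref{L.isolated} provides a time $t_*\in\ell\ZZ\cap[0,\ell_0]$ such that $[t_*,t_*+\ell]$ is $\rho$-isolated in $[-T,T]$. We apply Lemma~\ref{L.additive} at each of these $O(M^4)$ times. Outside a further set of measure $M^{-1}$, we obtain
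\[
\Delta\leq2g_j(0,t_*)+C_1\log(1/\rho)\leq C(T/T_*)^\gamma\log M\,.
\]
On the remaining set we use~\eqref{L2} and the Cauchy--Schwarz inequality. This proves~\eqref{doubling}.

Now take $M:=M_0(T/\ep)^4$ and $T_*:=\tau_0$. By Lemma~\ref{L.tame}, $\mu(\cG^c)\leq M^{-1/2}$, so the right-hand side of~\eqref{doubling} is at most $CT^{\gamma-1}\log^2(2T/\ep)$. Adding these bounds for $T,2T,4T,\dots$ yields~\eqref{rate}.
\end{proof}

\section{Hyperbolicity of the random Hamiltonian system on $\RR^d$}\label{S.positive}

Throughout this section $L=\infty$. We start with high energies. The shell $(E,2E)$ for the potential~$W$ is mapped, by rescaling the momentum and the time, to the shell $I=(1,2)$ for $U=\ep W$ with $\ep:=1/E$. The Lyapunov exponents of the former system are $E^{1/2}$ times those of the latter. We let $\ep$ be small and put
\[
T_0:=\ep^{-1.1}\,.
\]
Up to this time, the trajectory does not turn:

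\begin{lemma}\label{L.ballistic}
Fix any $C_2\geq2$. For small~$\ep$, the following holds outside a set of $\mu$-measure $\ep^{10}$. For all $|t|,|t'|\leq\ep^{-C_2}$ with $|t-t'|\leq T_0$,
\[
|p(t)-p(t')|\leq\ep^{0.09}\,,\qquad1.4\leq|p(t)|\leq2.1\,,
\]
and the $C^2$ norm of $W$ on the ball of radius~$2$ centered at $q(t)$ is at most $\ep^{-0.001}$.
\end{lemma}

\begin{proof}
Let $\tau_1:=\ep^{-0.4}$. For fixed $p$ with $1\leq|p|\leq3$, the Gaussian vector $\int_0^{\tau_1}\nabla W(tp)\,dt$ has variance at most
\[
C\int|\xi|^2m(\xi)^2\min\{\tau_1,|\xi\cdot p|^{-1}\}^2\,d\xi\leq C\tau_1\,.
\]
Outside a set of measure $\exp(-\ep^{-c})$, its length is therefore at most $\ep^{-0.001}\tau_1^{1/2}$, and $\|W\|_{C^2(B_{10\tau_1})}\leq\ep^{-0.001}$. In that case $|p(t)|$ satisfies the stated bounds for $0\leq t\leq\tau_1$, by conservation of energy. Moreover, $|p(t)-p|\leq\ep^{0.599}$ and $|q(t)-tp|\leq\ep^{0.199}$ for those times. Comparing the force along the trajectory with the force along the straight line, we get
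\[
|p(\tau_1)-p|\leq\ep^{0.999}\big(\tau_1^{1/2}+\tau_1\ep^{0.199}\big)\leq2\ep^{0.798}\,.
\]
By the invariance of~$\mu$, we can assume that the same holds starting from each multiple of $\tau_1$ in the relevant range. Since $T_0/\tau_1=\ep^{-0.7}$, the lemma follows.
\end{proof}

\begin{proposition}\label{P.high}
There is $c>0$ such that, with $\la_*:=c\ep^{1.02}$, the function
\[
Y:=\Big(\la_*-\frac{g_D(T_0)-g_{D-1}(T_0)}{T_0}\Big)_++\frac{g_D(T_0)}{T_0}-\La_D
\]
satisfies $\int Y\,d\mu\leq\ep^{0.07}\la_*$ for all small~$\ep$.
\end{proposition}

\begin{proof}
We first bound the integral of the last two terms. Let $C_2:=3/(1-\gamma)$. For $T=2^kT_0\leq\ep^{-C_2}$, we use~\eqref{doubling} with $T_*:=T_0$ and $M:=\ep^{-4C_2-20}$. On the event of Lemma~\ref{L.ballistic}, one has $|q(t)-q(t')|\geq|t-t'|$ for $|t-t'|\leq T_0$. Hence $\mu(\cG^c)\leq2\ep^{10}$. At the first dyadic time beyond $\ep^{-C_2}$ we use~\eqref{rate}. Adding up these estimates,
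\begin{equation}\label{loss}
\int\Big(\frac{g_D(T_0)}{T_0}-\La_D\Big)d\mu\leq C\,T_0^{-1}\log(1/\ep)=C\ep^{1.1}\log(1/\ep)\,.
\end{equation}

For the first term, fix $p$ and let
\[
b:=\ep^{-0.49}\,,\qquad n:=\lfloor T_0/b\rfloor-2\,.
\]
On the event of Lemma~\ref{L.ballistic}, $\Gamma:=q|_{[0,T_0]}$ is a graph $y=f(x)$ over $[0,(n+2)b]$ with small $f'$ and~$f''$. We apply Lemma~\ref{L.resample} with $\Psi(\Gamma)\xi:=cb^{-1/2}\psi_{f,\xi}$, where $\xi\in\cS^n$ and $\psi_{f,\xi}$ is given by Lemma~\ref{L.tube} with $\rho=1$.

Outside a set of measure $2\ep^{10}$, the velocity along $\Gamma$ obeys the bounds of Lemma~\ref{L.ballistic}, and the first and second derivatives of $W'=W-\Psi(\Gamma)\xi$ along $\Gamma$ are $O(\ep^{-0.001})$. These are conditions on $(W',\Gamma)$, and we condition on this pair. As $\ep^{0.999}b^2\to0$, the bound~\eqref{freecond} holds for the potential $\ep W'$ on each of the $n$ blocks. Therefore, in the variables~\eqref{rescale}, $A(0,T_0)$ is a product of the form considered in Lemma~\ref{L.growth}, with
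\[
\si=c\ep b^{3/2}v_0^{-2}\,,\qquad\si^2n\geq c\ep^{-0.08}\,.
\]
The change of variables modifies the logarithms of the singular values by $O(\log(1/\ep))$. Hence, outside a set of measure $3\ep^{10}$,
\[
g_D(T_0)-g_{D-1}(T_0)=\log s_D(A(0,T_0))\geq c\ep^{-0.08}=\la_*T_0\,.
\]
Since $\log s_D\geq0$ always, the first term of $Y$ has integral at most $3\ep^{10}\la_*$. Together with~\eqref{loss}, this proves the proposition.
\end{proof}

The relevance of $Y$ comes from~\eqref{kingman}. Indeed, $\la_D=\La_D-\La_{D-1}$ is at least $\La_D-\bE_\mu[g_{D-1}(T_0)/T_0\,|\,\cI]$, and $\bE_\mu[g_D(T_0)/T_0\,|\,\cI]\geq\La_D$. Consequently,
\begin{equation}\label{Y}
(\la_*-\la_D)_+\leq\bE_\mu[Y\,|\,\cI]\,.
\end{equation}
So Proposition~\ref{P.high} shows that $\la_D\geq\la_*/2$ outside a set of measure $2\ep^{0.07}$.

To reach arbitrary energies, we use that the potential has wide and deep wells, inside which the kinetic energy is large.

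\begin{theorem}\label{T.pos}
Let $U=W^\infty$. For every nonempty bounded open interval~$I$, one has $\int\la_D\,d\mu>0$.
\end{theorem}

\begin{proof}
By what we have just proved, $\la_D$ is positive on a set of positive measure in some high energy shell. Covering that shell by translates of~$I$, we find $E\in\RR$ such that the integral of $\la_D$ for the interval $I+E$ is a number $\la'>0$.

For large $R$, choose a smooth $R\ZZ^d$-periodic function $u_R\geq-E$ with $|\nabla u_R|+|\nabla^2u_R|\leq1$. We require that $u_R\geq R^{1/2}$ on the boundary of the cell $[0,R]^d$, and that $u_R=-E$ at the points of the cell whose distance to the boundary is at least $R^{3/4}$. Let $U_0$ be a uniformly distributed translate of~$u_R$, and let $\mu_R$ be the measure associated with $W+U_0$ and~$I$.

On any fixed ball, $U_0=-E$ with a probability that tends to~1 as $R\to\infty$. By~\eqref{L2}, for each fixed~$T$, the integral $\int g_j(T)\,d\mu_R$ therefore converges to the corresponding integral for $W$ and $I+E$. The estimate~\eqref{rate} is uniform in~$R$, so $\int\la_D\,d\mu_R\to\la'$.

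Call a cell {\em confining}\/ if the potential exceeds $\sup I$ on its boundary. By Lemma~\ref{L.basic}, the cell that contains the origin is confining with a probability that tends to~1. Since $\la_D$ is bounded in $L^2(\mu_R)$, the confining cells give a positive contribution to $\int\la_D\,d\mu_R$ when $R$ is large.

Fix such an~$R$. With positive probability, the potential $W+u_R$ has the following property: the cell $[0,R]^d$ is confining, and a positive-volume set of the trajectories inside it have energy in~$I$ and $\la_D>0$. This property only depends on the restriction of the potential to the cell. There, $u_R$ coincides with a compactly supported smooth function, which belongs to~$\cH$. By the Cameron--Martin theorem, $W$ also has this property with positive probability. The theorem follows by stationarity.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S.proof}

The change of variables $(q,t)\mapsto(Lq,Lt)$ transforms the flow of $H^L$ into the flow on $\TT_L\times\RR^d$ with potential~$W^L$. It preserves the energy and the ratios of volumes, and it divides the Lyapunov exponents by~$L$. We work with this flow, and we allow for a fixed factor $\ep$ in the potential. For a function $\varphi$ of the potential and of the point of phase space, we write
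\[
\langle\varphi\rangle_L:=(2\pi L)^{-d}\int_{\{H\in I\}}\varphi\,dq\,dp\,,\qquad\langle\varphi\rangle_\infty:=\int\varphi\,d\mu\,,
\]
where the last measure is that of the case $L=\infty$.

\subsubsection*{Convergence of the averages}

Let $\varphi$ be one of the functions $1$, $g_j(T)$ and $(1+|\nabla^2U(q)|)^2$, or the first term of~$Y$. Then $\langle\varphi\rangle_L$ is the average over $\TT_L$ of $\Phi(W^L(\cdot+q))$, where
\[
\Phi(W):=\int_{\{H(0,p)\in I\}}\varphi\,dp\,.
\]
The functional $\Phi$ is continuous in $C^2_{\rm loc}$ at every potential whose flow is complete, and $\Phi(W^L)$ is bounded in $L^{3/2}(\bP)$ uniformly in~$L$. By stationarity and Jensen's inequality, for every $r>0$,
\[
\bE\big|\langle\varphi\rangle_L-\langle\varphi\rangle_\infty\big|\leq\bE\bigg|\frac1{|B_r|}\int_{B_r}\Phi(W^L(\cdot+q))\,dq-\langle\varphi\rangle_\infty\bigg|\,.
\]
By Lemma~\ref{L.basic}, as $L\to\infty$ the right-hand side tends to the same expression for~$W^\infty$. This in turn tends to~0 as $r\to\infty$, by Wiener's ergodic theorem. Hence $\langle\varphi\rangle_L\to\langle\varphi\rangle_\infty$ in $L^1(\bP)$.

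For each realization, the difference $\langle g_j(T)/T\rangle_L-\langle\La_j\rangle_L$ is nonnegative. By~\eqref{rate}, its expectation tends to~0 as $T\to\infty$, uniformly in $L\leq\infty$. Therefore the convergence in $L^1(\bP)$ also holds for $\varphi=\La_j$, and thus for $\varphi=\la_j$ and $\varphi=Y$.

\subsubsection*{Hyperbolicity on a set of positive volume}

Take $\ep=1$. Item~(i) holds with $\bar\la_j:=\langle\la_j\rangle_\infty/\langle1\rangle_\infty$, and these constants are positive by Theorem~\ref{T.pos}. By~\eqref{L2} and Birkhoff's theorem,
\[
\langle\la_D^2\rangle_L\leq\big\langle(1+|\nabla^2U|)^2\big\rangle_L\,,
\]
and the right-hand side converges in probability to a constant. The Cauchy--Schwarz inequality then shows that, with a probability tending to~1, one has $\la_D\geq\bar\la_D/2$ on a fixed positive fraction of the shell. This is item~(ii).

\subsubsection*{High energies}

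Take $\ep:=1/E$ and $I=(1,2)$, as in Section~\ref{S.positive}. The argument that led to~\eqref{Y} applies to each realization on~$\TT_L$, and it gives $\langle(\la_*-\la_D)_+\rangle_L\leq\langle Y\rangle_L$. By Proposition~\ref{P.high}, with a probability tending to~1, the right-hand side is at most $2\ep^{0.07}\la_*$. Also, $\langle1\rangle_L$ converges in probability to $\langle1\rangle_\infty$, which is bounded below uniformly for small~$\ep$. So $\la_D\geq\la_*/2$ outside a fraction $C\ep^{0.07}\leq E^{-1/20}$ of the shell. In the original variables, this lower bound reads $\la_D\geq cLE^{-0.52}\geq L/E$. This proves item~(iii), and hence the theorem.

\subsubsection*{Proof of Corollary~\ref{cor}}

The flow is of class $C^{1,\alpha}$ and preserves the volume of the relatively compact set~$\Omega_I^L$. By Pesin's formula~\cite{BP}, its metric entropy is the average of $\la_1+\cdots+\la_{d-1}$, so the first assertion follows from item~(i).

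Let $F$ be a $C^1$ first integral. Its differential is invariant under the flow and bounded on~$\Omega^L_I$. Therefore it vanishes on the Hamiltonian vector field and on the stable and unstable Oseledets subspaces. At almost every hyperbolic point these span $\ker dH^L$, so $dF\wedge dH^L=0$ there. The second assertion now follows from item~(ii).\hfill\qed

\begin{thebibliography}{99}

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge Univ. Press, Cambridge, 2007.

\bibitem{BDQ} S. Bednarski, J. DeWitt and A. Quas, \emph{Effective gaps in singular values of non-stationary matrix products subject to random noise}, preprint.

\bibitem{BT} P. Berger and D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. \textbf{349} (2019), 1234--1288.

\bibitem{BXYa} A. Blumenthal, J. Xue and Y. Yang, \emph{Lyapunov exponents for random perturbations of coupled standard maps}, arXiv:2004.10626.

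\bibitem{BXY} A. Blumenthal, J. Xue and L.-S. Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. \textbf{185} (2017), 285--310.

\bibitem{Bo} V. I. Bogachev, \emph{Gaussian measures}, Amer. Math. Soc., Providence, 1998.

\bibitem{Br} A. Brudnyi, \emph{On local behavior of analytic functions}, J. Funct. Anal. \textbf{169} (1999), 481--493.

\bibitem{BCI} D. Burago, D. Chen and S. Ivanov, \emph{Flexibility of sections of nearly integrable Hamiltonian systems}, arXiv:2009.11651.

\bibitem{Co} G. Contreras, \emph{Geodesic flows with positive topological entropy, twist maps and hyperbolicity}, Ann. of Math. \textbf{172} (2010), 761--808.

\bibitem{DL} V. Donnay and C. Liverani, \emph{Potentials on the two-torus for which the Hamiltonian flow is ergodic}, Comm. Math. Phys. \textbf{135} (1991), 267--302.

\bibitem{EGP} A. Enciso, M. Garz\'on and D. Peralta-Salas, \emph{Low-energy dynamics in generic potential fields: Hyperbolic periodic orbits and non-ergodicity}, arXiv:2510.06073.

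\bibitem{EPR} A. Enciso, D. Peralta-Salas and \'A. Romaniega, \emph{Non-integrability and chaos for natural Hamiltonian systems with a random potential}, arXiv:2204.05964.

\bibitem{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. \textbf{154} (2001), 155--203.

\bibitem{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms~I}, Ann. of Math. \textbf{165} (2007), 89--170.

\bibitem{KP} H. Kesten and G. Papanicolaou, \emph{A limit theorem for stochastic acceleration}, Comm. Math. Phys. \textbf{78} (1980), 19--63.

\bibitem{Kn} A. Knauf, \emph{Ergodic and topological properties of Coulombic periodic potentials}, Comm. Math. Phys. \textbf{110} (1987), 89--112.

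\bibitem{KS} A. Knauf and C. Schumacher, \emph{Classical motion in random potentials}, Ergodic Theory Dynam. Systems \textbf{33} (2013), 557--593.

\bibitem{LRR} A. Lazrag, L. Rifford and R. Ruggiero, \emph{Franks' lemma for $C^2$-Ma\~n\'e perturbations of Riemannian metrics and applications to persistence}, J. Mod. Dyn. \textbf{10} (2016), 379--411.

\bibitem{MM} L. Markus and K. R. Meyer, \emph{Generic Hamiltonian dynamical systems are neither integrable nor ergodic}, Mem. Amer. Math. Soc. \textbf{144} (1974).

\bibitem{NS} F. Nazarov and M. Sodin, \emph{Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions}, J. Math. Phys. Anal. Geom. \textbf{12} (2016), 205--278.

\bibitem{OAI} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint (2026), github.com/openai/math.

\bibitem{SVW} C. Shubin, R. Vakilian and T. Wolff, \emph{Some harmonic analysis questions suggested by Anderson--Bernoulli models}, Geom. Funct. Anal. \textbf{8} (1998), 932--964.

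\bibitem{Sl} S. Slijep\v cevi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.

\end{thebibliography}

\end{document}
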